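\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\nae}{\mathbf{NAE}_2}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\One}{\mathsf{One}}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\Low}{\mathsf{Low}}
\newcommand{\Act}{\mathsf{Act}}
\newcommand{\Light}{\mathsf{Light}}
\newcommand{\Heavy}{\mathsf{Heavy}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Tile}{\mathsf{Tile}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\price}{\mathrm{price}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
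\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Tilings and the Integrality Gap:\\ The Approximability of Min-CSPs Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ene, Vondr\'ak and Wu proved that for every Min-CSP with the Not-Equal
predicate, it is Unique-Games-hard to beat the integrality gap of the Basic LP.
They also announced, and later withdrew, a general rounding algorithm that
matches this gap. For maximization CSPs and the basic SDP, such an algorithm
exists and the optimal ratio can be computed to any precision. We show that
minimization is different.

(1) For every large $\lambda$, we transform a Turing machine into a finite
language of unary and binary cost functions. Its integrality gap and its optimal
approximation ratio are $\lambda$ if the machine runs forever, and $\lambda^2$
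if it halts. The hardness is NP-hardness. Thus the approximability of a Min-CSP
cannot be computed, even within a constant factor.

(2) The withdrawn rounding theorem is true for polynomial-size circuits. It is
true for polynomial-time algorithms if and only if every total NP search problem
with unary input can be solved in polynomial time.

(3) If one such search problem cannot be solved in time $2^{O(n^\delta)}$ for
some $\delta>0$, then there is a fixed Min-CSP whose optimum can be estimated
within $\lambda$, although no polynomial-time algorithm finds a solution within
a factor smaller than $\lambda^2$.

The construction also applies to promise CSPs. It shows that their tractability
is undecidable unless $P=NP$, and it separates search from decision under the
assumption in (3).
\end{abstract}

\section{Introduction}

This paper is about {\em minimization constraint satisfaction problems}, a
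family that includes Multiway Cut with a fixed number of terminals and Metric
Labeling with a fixed metric. Each problem in the family is specified by a
{\em language} $\Gamma$, which is a finite set of cost functions on a finite
domain.

\medskip
\noindent{\bf Min-CSP}$(\Gamma)$: {\em Given variables and a weighted sum of
functions from $\Gamma$ applied to them, assign a domain element to each
variable so that the sum is as small as possible.}

\medskip
The standard relaxation of this problem is the {\em Basic LP}. We write $\lp$ for
its value, $\opt$ for the true optimum, and $\gap(\Gamma)$ for the worst ratio
between them. For a factor $\beta\ge1$ there are three tasks, each at least as
hard as the previous one.

\medskip
\noindent{\bf $\beta$-estimation}: {\em Output a number between $\opt$ and
$\beta\cdot\opt$.}

\medskip
\noindent{\bf $\beta$-approximation}: {\em Output an assignment of cost at most
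$\beta\cdot\opt$.}

\medskip
\noindent{\bf $\beta$-rounding}: {\em Output an assignment of cost at most
$\beta\cdot\lp$.}

\medskip
For maximization CSPs, the three tasks are well understood, with the basic SDP in
place of the LP. Raghavendra \cite{Rag08} showed that its integrality gap is the
threshold of approximability under the Unique Games Conjecture. Raghavendra and
Steurer \cite{RS09} gave a rounding algorithm that attains this gap up to
$\eps$, and an algorithm that computes the gap up to $\eps$. These results allow
an additive error proportional to the total weight. They therefore do not cover
minimization, where the optimum may be a tiny fraction of that weight.

Ene, Vondr\'ak and Wu \cite{EVW15}, extending \cite{MNRS08}, proved the
counterpart of Raghavendra's theorem. If $\Gamma$ contains the Not-Equal
predicate, then estimation within less than $\gap(\Gamma)$ is
Unique-Games-hard. The conference version of their paper also claimed a
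$(\gap(\Gamma)+\eps)$-rounding algorithm for every $\Gamma$, but the proof had
errors and the claim was withdrawn. Dalmau, Krokhin and Manokaran \cite{DKM18}
later characterized the finiteness of the gap by the existence of Lipschitz
distributions of rounding functions. They left open how to sample from such
distributions in general. The value of the gap is also hard to pin down: for
Multiway Cut, it is known to lie between $1.2325$ \cite{CM26} and $1.2787$
\cite{BHPZ26}. So two parts of the theory were missing. Can the optimal ratio be
computed? Can it be attained by an efficient algorithm?

\medskip
\noindent{\bf Our contribution.}
We answer the first question negatively, and the second negatively under a
complexity assumption. The assumption concerns {\em unary total search
problems}. Such a problem is given by a polynomial-time verifier that, for every
$n$, accepts at least one witness of length $\mathrm{poly}(n)$. The task is to
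find a witness given $1^n$. An example is to factor $2^n-1$ into primes. If all
these problems can be solved in polynomial time, then $NE\cap coNE=E$.

\medskip
\noindent{\bf Concrete results:}
\begin{itemize}
\item For every rational $\lambda\ge5000$, it is undecidable whether a given
language has gap $\lambda$ or gap $\lambda^2$. For the languages in the proof,
the gap is also the exact threshold between polynomial-time approximation and
NP-hardness (Theorem~\ref{thm:undecidable}). Hence no algorithm computes the gap
within any constant factor, and the same holds for the optimal approximation
ratio unless $P=NP$.
\item Every language with finite gap has a $(\gap(\Gamma)+\eps)$-rounding
algorithm that uses polynomial advice (Theorem~\ref{thm:advice}). The advice can
be removed for all languages if and only if all unary total search problems can
be solved in polynomial time (Theorem~\ref{thm:rounding}).
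\item Suppose that some unary total search problem cannot be solved in time
$2^{O(n^\delta)}$, for some $\delta>0$. Then for every large $\lambda$ there is
a language with polynomial-time $\lambda$-estimation and no polynomial-time
$\beta$-approximation for any $\beta<\lambda^2$ (Theorem~\ref{thm:separation}).
So the withdrawn claim also fails for algorithms that do not use the LP.
\end{itemize}
All the languages that we construct contain Not-Equal and have arity at most
two. None of the proofs uses the Unique Games Conjecture.

\medskip
\noindent{\bf Promise CSPs.}
Each of our languages is built from a promise CSP template. As a by-product, we
show that polynomial-time templates cannot be told apart from NP-hard ones by an
algorithm, unless $P=NP$. Under the assumption above, we also obtain a template
whose decision problem is in $P$ and whose search problem is not
(Corollary~\ref{cor:pcsp}). Whether search and decision are equivalent for
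promise CSPs is a basic question of that area \cite{BBKO21,Lar25}. We do not
know of an earlier proof of either statement.

\medskip
\noindent{\bf Discussion.}

\noindent{\em Earlier separations.}
Feige and Jozeph \cite{FJ15} used total search problems to separate estimation
from approximation, for optimization problems outside the CSP framework. The
closest work to ours is that of Larrauri \cite{Lar25}. He encoded tilings in
promise CSPs to show that solvability by the Basic LP is undecidable, and that
solving all the instances accepted by the LP can be as hard as total search. The
idea of forcing a rounding function to contain a tiling is his. We need two
further properties. First, the rounding must tolerate LP solutions that are
slightly infeasible, with a loss linear in the error. Second, the tiling must be
forced on instances that have good {\em integral} solutions. The second property
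is what gives lower bounds against all algorithms.

\noindent{\em Fine patterns in a Lipschitz rounding.}
Because of the Not-Equal predicate, a good rounding may separate two fractional
points at distance $\delta$ only with probability $O(\delta)$. This seems to
leave no room for a large tiling. However, a rounding can afford a pattern of
resolution $h$ if it shows the pattern only with probability $O(h)$. We choose a
random threshold $\theta$, and show the pattern at a pair $(p,h)$ only when
$p<\theta\le p+h$. A fixed pair is unlikely to qualify. Yet every walk from $0$
to $1$ crosses the threshold, so every solution reveals the pattern somewhere.

\noindent{\em Scope.}
Our languages are designed for the purpose, and they say nothing about the value
of the gap for Multiway Cut. Each contains one unary function with three
positive values, as the definition in \cite{EVW15} allows. We do not know
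whether the results hold when all cost functions are $\{0,1\}$-valued.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:advice} defines the Basic LP and gives the algorithm with
advice. Section~\ref{sec:construction} constructs our languages and bounds their
gap from above. Section~\ref{sec:symmetric} shows how to read a tiling off a
cheap assignment, and deduces the hardness of rounding. Section~\ref{sec:lc}
combines this with Label Cover to prove the remaining results.

\section{Approximation with Advice}
\label{sec:advice}

\noindent{\bf The Basic LP.}
A language $\Gamma$ on a finite domain $Q$ is a finite set of functions
$\phi:Q^r\to[0,1]$ with rational values. We always assume that $\Gamma$ contains
$\nae$, which is $0$ on equal arguments and $1$ otherwise. An instance $I$
consists of constraints $e$, each with a function $\phi_e\in\Gamma$, a tuple of
variables $(v_1,\dots,v_r)$ and a positive rational weight $w_e$.

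For distributions $p_1,\dots,p_r$ on $Q$, let $\hat\phi(p_1,\dots,p_r)$ be the
least expected value of $\phi$ over all distributions on $Q^r$ with these
marginals. If $p$ gives a distribution $p_v$ to each variable $v$, put
$$\lp(I,p)=\sum_e w_e\,\hat\phi_e(p_{v_1},\dots,p_{v_r}),\qquad
\lp(I)=\min_p\lp(I,p).$$
Then $\gap(\Gamma)$ is the least $\alpha$ such that $\opt(I)\le\alpha\,\lp(I)$
for all $I$. We allow a variable to occur twice in a constraint. This affects
none of our results: a repeated occurrence can be replaced by a new variable,
tied to the old one by a sufficiently heavy $\nae$ constraint.

\begin{theorem}
\label{thm:advice}
Let $\gap(\Gamma)<\infty$ and $\eps>0$. There is a unary total search problem
$\Pi$ and a polynomial-time $(\gap(\Gamma)+\eps)$-rounding algorithm for
Min-CSP$(\Gamma)$ that uses, as advice, a witness of $\Pi$ for one input $1^N$.
Here $N$ is a constant multiple of the number of constraints.
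\end{theorem}

We first reduce the precision of the LP solution. Let $\Delta_N$ be the set of
distributions on $Q$ whose probabilities are multiples of $1/N$.

\begin{lemma}
\label{lem:precision}
Let $\beta\ge1$ and $\eps>0$ be rational. Suppose that, given $I$ and $p$ with
all $p_v\in\Delta_N$, one can find an assignment of cost at most
$\beta\,\lp(I,p)$ in time $\mathrm{poly}(|I|,N)$. Then there is a
polynomial-time $(\beta+\eps)$-rounding algorithm. It makes one such call, with
$N$ a constant multiple of the number of constraints.
\end{lemma}

\begin{proof}
Let $\kappa$ be the least positive value of a function in $\Gamma$, let $r$ be
the largest arity, and let $t$ be the number of constraints. Solve the LP, and
call its value $\Lambda$. Move each optimal marginal to $\Delta_N$, by total
variation distance at most $|Q|/N$. This changes each term $\hat\phi_e$ by at
most $r|Q|/N$.

If $\Lambda>0$, reduce all weights above $W=2(\beta+\eps)\Lambda/\kappa$ to $W$.
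The new marginals then have cost at most $\Lambda+tWr|Q|/N$. This is at most
$(1+\eps/\beta)\Lambda$ when $N$ is a large enough multiple of $t$. We obtain an
assignment of cost at most $(\beta+\eps)\Lambda<W\kappa$ under the reduced
weights. It pays nothing on the constraints whose weight was reduced, so its
true cost is the same.

If $\Lambda=0$, set all weights to $1$. We obtain an assignment of cost at most
$\beta tr|Q|/N<\kappa$, hence of cost $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:advice}]
Fix a rational $\beta$ with $\gap(\Gamma)\le\beta\le\gap(\Gamma)+\eps/2$. As in
\cite{DKM18}, consider the universal instance. Its variables are the points of
$\Delta_N$, and it has a constraint for every $\phi\in\Gamma$ and every tuple of
points. We claim that there is a distribution on maps $g:\Delta_N\to Q$ with
\begin{equation}
\label{eq:universal}
\E_g\big[\phi(g(p_1),\dots,g(p_r))\big]\le\beta\,\hat\phi(p_1,\dots,p_r)
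\quad\text{for all of these constraints.}
\end{equation}
Otherwise, Farkas' lemma gives nonnegative rational weights under which every
$g$ costs more than $\beta$ times the weighted sum of the values
$\hat\phi(p_1,\dots,p_r)$. That sum is the cost of the LP solution that gives
each point itself as its marginal. This contradicts $\beta\ge\gap(\Gamma)$.

The system (\ref{eq:universal}) has $\mathrm{poly}(N)$ inequalities, so a basic
solution has polynomial support and polynomial bit length. It can be verified in
polynomial time. Finding it is therefore a unary total search problem. Given it,
we try the assignment $v\mapsto g(p_v)$ for each $g$ in the support. The best
one costs at most $\beta\,\lp(I,p)$, and Lemma~\ref{lem:precision} applies.
\end{proof}

\section{Min-CSPs from Tilings}
\label{sec:construction}

A {\em tiling system} $\cT$ consists of a finite set $\Sigma$ of tiles, an
origin tile $\sigma_0$, and relations
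$\mathrm{Hor},\mathrm{Ver}\subseteq\Sigma^2$. An {\em $L$-tiling} is a map
$T:\{0,\dots,L-1\}^2\to\Sigma$ with $T(0,0)=\sigma_0$, in which all pairs
$(T(i,j),T(i+1,j))$ lie in $\mathrm{Hor}$ and all pairs $(T(i,j),T(i,j+1))$ lie
in $\mathrm{Ver}$. A {\em tiling of the quadrant} is such a map on
$\{0,1,2,\dots\}^2$.

Throughout, $D\ge1$ is an integer, $d=2D+5$, and $\lambda\ge13d^3$ is rational.
For $D=1$, any $\lambda\ge5000$ will do. We construct a language
$\Gamma(\cT,D,\lambda)$, computable from its parameters, and prove the
following.

\begin{theorem}
\label{thm:upper}
The gap of $\Gamma(\cT,D,\lambda)$ is at most $\lambda^2$. If $\cT$ tiles the
quadrant, then the gap is at most $\lambda$.
\end{theorem}

\subsection{The axioms}

A {\em system} is a set with three relations $\Zero(x)$, $\One(x)$ and
$\Sum(x,y,z)$. The sets $[0,1]$ and $\{0,1\}$ are systems, with the meanings
$x=0$, $x=1$ and $x+y=z$. A {\em model} on a system is an interpretation of the
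following {\em auxiliary relations} that satisfies the axioms below:
$$\Low(x),\quad \Act(\gamma),\quad \Light_\gamma(x),\quad \Heavy_\gamma(x),\quad
x\le_\gamma y,\quad \Next_\gamma(x,y),\quad
\Tile^\sigma_\gamma(\bx,\by)\ \ (\sigma\in\Sigma).$$
Here $\gamma=(p,h)$ is a pair of elements, which count as arguments of the
relation, and $\bx,\by$ are $D$-tuples of elements. We call $\gamma$
{\em active} if $\Act(\gamma)$ holds. The reader may think of an active pair as
a ruler whose cells have length about $h$.

We write $x<_\gamma y$ if $y\le_\gamma x$ fails, and $x\sim_\gamma y$ if both
inequalities hold. For active pairs $\gamma$ and $\gamma'=(p',h')$, we write
$\gamma\prec\gamma'$ if $\Light_\gamma(h')$ fails. In the axioms, all variables
are universally quantified, and $\gamma=(p,h)$ and $\gamma'=(p',h')$ range over
active pairs.

\begin{enumerate}
\item[(A1)] $\Zero(x)$ implies $\Low(x)$, and $\One(x)$ implies $\neg\Low(x)$.
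If $\Sum(x,y,z)$, $\Low(x)$ and $\neg\Low(z)$, then $(x,y)$ is active.
\item[(A2)] If $\neg\Light_\gamma(x)$, then $(p,x)$ is active.
\item[(A3)] The relation $\prec$ is irreflexive and transitive. If
$\gamma'\not\prec\gamma$, then $\Heavy_\gamma(h')$.
\item[(A4)] If $\Sum(x,y,z)$ and $\Heavy_\gamma(y)$, then $\Heavy_\gamma(z)$.
\item[(A5)] The relation $\le_\gamma$ is a total preorder. Elements satisfying
$\Zero$ are least and elements satisfying $\One$ are greatest. If $\Sum(x,y,z)$,
then $x\le_\gamma z$.
\item[(A6)] If $\Sum(x,y,z)$, $\Light_\gamma(y)$ and
$x'\sim_\gamma x<_\gamma z$, then $\Next_\gamma(x',z)$. If $\Next_\gamma(x,z)$,
then no $y$ satisfies $x<_\gamma y<_\gamma z$.
\item[(A7)] If $\Sum(x,y,z)$, $\Sum(z,y',z')$, $\Heavy_\gamma(y)$ and
$\Heavy_\gamma(y')$, then $x<_\gamma z'$.
\item[(A8)] $\Tile^\sigma_\gamma(\bx,\by)$ holds for exactly one $\sigma$,
denoted $T_\gamma(\bx,\by)$. If $\Zero(z)$, then
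$T_\gamma((z,\dots,z),(z,\dots,z))=\sigma_0$.
\item[(A9)] Let $k\in[D]$. Suppose that $\Zero(z)$, $\One(o)$,
$\Next_\gamma(x_k,x')$, and $x_j\sim_\gamma o$ for all $j>k$. Put
$\bx'=(x_1,\dots,x_{k-1},x',z,\dots,z)$. Then
$$(T_\gamma(\bx,\by),T_\gamma(\bx',\by))\in\mathrm{Hor}\quad\text{and}\quad
(T_\gamma(\by,\bx),T_\gamma(\by,\bx'))\in\mathrm{Ver}.$$
\end{enumerate}

No axiom needs more than $d=2D+5$ variables. So the axioms form a finite list of
{\em rules} in variables $x_1,\dots,x_d$. The premise of a rule is a conjunction,
possibly empty, of $\Zero$, $\One$ and $\Sum$ atoms. Its conclusion is a Boolean
combination of auxiliary atoms.

\subsection{The language}

Let $A=\{0,1\}^d$. Let $B$ be the finite set of all interpretations of the
auxiliary relations on the set $[d]$, whether or not they satisfy any axioms.
If $b$ is an interpretation on a set $Y$ and $u:[d]\to Y$ is a map, the
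{\em pull-back} $u^*b\in B$ declares an atom true at $(i_1,\dots,i_r)$ when $b$
declares it true at $(u(i_1),\dots,u(i_r))$. We define two kinds of relations,
each with an $A$-version and a $B$-version.

\begin{itemize}
\item For each rule $\rho$ there is a unary relation $U_\rho$. The set
$U_\rho^A$ consists of the vectors in $A$ that satisfy the premise of $\rho$.
The set $U_\rho^B$ consists of the interpretations in which the conclusion of
$\rho$ holds at $(1,\dots,d)$.
\item For each map $\pi:[d]\to[d]$ there is a binary relation $E_\pi$, with
$E_\pi^A=\{(a,a\circ\pi):a\in A\}$ and $E_\pi^B=\{(b,\pi^*b):b\in B\}$.
\end{itemize}
A map $A\to B$ is a {\em homomorphism} if it sends $S^A$ into $S^B$ for each of
these relations $S$.

The domain of $\Gamma(\cT,D,\lambda)$ is the disjoint union $A\cup B\cup\{*\}$.
For each relation $S$ above, the language contains the function $\phi_S$ that is
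$0$ on $S^A\cup S^B\cup\{(*,\dots,*)\}$ and $1$ elsewhere. For the identity map
$\pi$, the function $\phi_{E_\pi}$ is $\nae$. The only other member of the
language is the unary function
$$\price(q)=\begin{cases}\lambda^{-2}&q\in A,\\ \lambda^{-1}&q\in B,\\
1&q=*.\end{cases}$$

\subsection{A random model on the unit interval}

Suppose that $T$ is a tiling of the quadrant. Choose $\theta\in(0,1]$,
$s\in[1,2)$ and $\xi\in[0,1)$ independently and uniformly. Let
$W=\{s2^k:k\in\mathbb{Z}\}$. On $[0,1]$, define
$$\Low(x)\iff x<\theta,\qquad \Act(p,h)\iff p<\theta\le p+h.$$
If $\gamma$ is not active, all relations with subscript $\gamma$ are false. If
$\gamma=(p,h)$ is active, then $h>0$. Let $w=w(h)$ be the least element of $W$
that is at least $h$, so that $w/2<h\le w$. Put
$\ind(x)=\lfloor x/w+\xi\rfloor$ and $m=\ind(1)$, and define
\begin{align*}
\Light_\gamma(x)&\iff x\le w, & x\le_\gamma y&\iff\ind(x)\le\ind(y),\\
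\Heavy_\gamma(x)&\iff x>w/2, & \Next_\gamma(x,y)&\iff\ind(y)=\ind(x)+1.
\end{align*}
Finally, let $T_\gamma(\bx,\by)=T(\langle\bx\rangle,\langle\by\rangle)$, where
$\langle\bx\rangle=\sum_{j=1}^D\ind(x_j)(m+1)^{D-j}$. For $x\in[0,1]^d$, let
$g(x)\in B$ be the pull-back of this interpretation along $x$.

\begin{lemma}
\label{lem:model}
For every $(\theta,s,\xi)$, this interpretation is a model. Consequently, if a
distribution on $S^A$ has means $y_1,\dots,y_r\in[0,1]^d$ in its $r\le2$
positions, then $(g(y_1),\dots,g(y_r))\in S^B$.
\end{lemma}

\begin{proof}
Axioms (A1), (A4), (A5) and (A8) follow directly from the definitions. For (A2),
if $x>w\ge h$ then $p+x\ge\theta$. For (A3), note that $\gamma\prec\gamma'$ is
equivalent to $w(h)<w(h')$. If $\gamma'\not\prec\gamma$, then
$h'>w(h')/2\ge w(h)/2$. Adding at most $w$ to a number raises its index by at
most one, which gives (A6). Adding more than $w$ raises it by at least one,
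which gives (A7). In (A9) we have $\langle\bx'\rangle=\langle\bx\rangle+1$.

The premise of a rule is a system of linear equations, so the mean of a
distribution on $U_\rho^A$ satisfies it. Its image under $g$ then satisfies the
conclusion. The means of a distribution on $E_\pi^A$ have the form $y$ and
$y\circ\pi$, and $g(y\circ\pi)=\pi^*g(y)$.
\end{proof}

Take $(\theta,s,\xi)=(\frac12,\frac32,0)$ and restrict the interpretation to
$\{0,1\}$. The only active pair is $(0,1)$, and it has $m=0$, so only the origin
tile is used. We thus get a model on $\{0,1\}$, and a homomorphism
$g_0:A\to B$, for {\em every} tiling system. In this model, the preorder of the
active pair has a single equivalence class.

\begin{lemma}
\label{lem:lipschitz}
For all $x,x'\in[0,1]^d$, we have
$\Pr[g(x)\ne g(x')]\le6d^3\,\|x-x'\|_\infty$.
\end{lemma}

\begin{proof}
Let $\delta=\|x-x'\|_\infty$. Some $\Low$ atom differs with probability at most
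$d\delta$. Each of the $d^2$ atoms $\Act$ differs with probability at most
$3\delta$. Any other difference occurs at a pair $(i,j)$ such that both
$(x_i,x_j)$ and $(x'_i,x'_j)$ are active. This event depends only on $\theta$,
and its probability is at most $\eta=\min(x_j,x'_j)$. Assume that $\eta>0$ and
condition on the event.

The point $s2^k$ is uniform on $[2^k,2^{k+1})$. Hence $W$ meets an interval
$J\subseteq[\eta/2,\infty)$ with probability at most $4|J|/\eta$. So, except
with probability $4d\delta/\eta$, no point of $W\cap[\eta/2,\infty)$ lies in the
closed interval between $x_l$ and $x'_l$ for any $l$. In that case
$w(x_j)=w(x'_j)$, and this common value $w$ is at least $\eta$. Since $w$ and
$w/2$ both lie in $W\cap[\eta/2,\infty)$, the atoms $\Light$ and $\Heavy$ of the
pair agree. The number $m$ is also the same for both points.

Over the choice of $\xi$, some $l$ has $\ind(x_l)\ne\ind(x'_l)$ with probability
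at most $d\delta/w\le d\delta/\eta$. If this does not happen, all the remaining
atoms of the pair agree. Thus each pair contributes at most
$\eta\cdot5d\delta/\eta=5d\delta$. The total is at most
$(d+3d^2+5d^3)\delta\le6d^3\delta$.
\end{proof}

\subsection{Rounding the Basic LP}

\noindent{\bf Randomized rounding.}
Given marginals $p$, let $\alpha_v=p_v(A)$. If $\alpha_v>0$, let
$x_v\in[0,1]^d$ be the mean of $p_v$ conditioned on $A$.
\begin{itemize}
\item Sample $g$ as above, and an independent uniform $\tau\in[0,1)$.
\item Give $v$ the label $g(x_v)$ if $\tau<\alpha_v$, and the label $*$
otherwise.
\end{itemize}

\begin{lemma}
\label{lem:round}
The expected cost of this assignment is at most $\lambda\,\lp(I,p)$.
\end{lemma}

\begin{proof}
A price constraint on $v$ has expected cost $\alpha_v/\lambda+(1-\alpha_v)$. Its
LP cost is at least $\alpha_v/\lambda^2+(1-\alpha_v)/\lambda$, which is
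$1/\lambda$ times this.

Consider a constraint $\phi_S$ on $(v_1,\dots,v_r)$, where $r\le2$. Let $\mu$ be
an optimal local distribution, let $c$ be its cost, and let $a=\mu(S^A)$. A
tuple that has an entry in $A$ and is not in $S^A$ has cost $1$. Therefore
$a\le\alpha_{v_i}\le a+c$ for each $i$. If $\tau\ge a+c$, all the variables of
the constraint get the label $*$ and the cost is $0$. The event
$a\le\tau<a+c$ has probability at most $c$.

It remains to consider $\tau<a$, which has probability $a$. Let $y_1,\dots,y_r$
be the means of $\mu$ conditioned on $S^A$. By Lemma~\ref{lem:model}, the labels
$g(y_i)$ satisfy the constraint. The point $x_{v_i}$ is a convex combination of
$y_i$, with coefficient $a/\alpha_{v_i}$, and another point of $[0,1]^d$. Hence
$\|x_{v_i}-y_i\|_\infty\le c/a$. By Lemma~\ref{lem:lipschitz}, the constraint is
violated with conditional probability at most $12d^3c/a$. Its expected cost is
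at most $(1+12d^3)c\le\lambda c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The constant assignment $*$ pays $1$ for each price constraint and nothing else.
The LP pays at least $\lambda^{-2}$ for each price constraint. This proves the
first claim, and Lemma~\ref{lem:round} proves the second.
\end{proof}

\section{Hardness from Symmetric Instances}
\label{sec:symmetric}

We now determine when the advice in Theorem~\ref{thm:advice} can be removed.

\begin{theorem}
\label{thm:rounding}
For every unary total search problem $\Pi$ and every rational $\lambda\ge5000$,
there is a language of arity two and gap at most $\lambda$ with the following
property. Any polynomial-time $\beta$-rounding algorithm with $\beta<\lambda^2$
yields a polynomial-time algorithm for $\Pi$.

Consequently, polynomial-time $(\gap(\Gamma)+\eps)$-rounding is possible for all
$\Gamma$ with finite gap and all $\eps>0$ if and only if every unary total
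search problem can be solved in polynomial time.
\end{theorem}

We use the classical simulation of Turing machines by tiles
\cite{Wang61,BGG97}. Successive rows record successive configurations, and the
origin tile forces the initial configuration and the left border. Machines start
on a blank one-way infinite tape, and a run stops when no move is available.

\begin{fact}
\label{fact:tiles}
From a nondeterministic Turing machine one can compute a tiling system such
that the following hold.
\begin{enumerate}
\item If the machine has an infinite run, then the system tiles the quadrant. If
the machine is also deterministic, the $L\times L$ corner of this tiling can be
computed in time $\mathrm{poly}(L)$.
\item From any $L$-tiling with $L\ge4(t+1)$, one can read off a run of $t$ steps
in polynomial time.
\end{enumerate}
\end{fact}

Given a unary total search problem $\Pi$, consider the machine that guesses and
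verifies a witness for $n=1,2,3,\dots$ in turn, and stops if a verification
fails. It has an infinite run, because $\Pi$ is total. Let $\cT_\Pi$ be its
tiling system. Then $\cT_\Pi$ tiles the quadrant. Moreover, there is a constant
$c_\Pi$ such that, for all $n\ge2$, any $L$-tiling with $L\ge n^{c_\Pi}$ reveals
a witness for $n$.

\subsection{From assignments to tilings}

\noindent{\bf The instance of a system.}
For a finite nonempty system $\cX$, the instance $I(\cX)$ has a variable for
each tuple $u\in\cX^d$. It has the following constraints, all of weight $1$:
\begin{itemize}
\item $\phi_{U_\rho}(u)$, whenever $u$ satisfies the premise of the rule $\rho$
in $\cX$;
\item $\phi_{E_\pi}(u,u\circ\pi)$, for all $u$ and all $\pi:[d]\to[d]$;
\item one price constraint, on an arbitrary variable.
\end{itemize}

\begin{lemma}
\label{lem:instance}
If some map $\cX\to\{0,1\}$ preserves $\Zero$, $\One$ and $\Sum$, then
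$\opt(I(\cX))\le\lambda^{-2}$. Conversely, an assignment of cost less than $1$
defines a model on $\cX$, in which each atom is read from the label of one
variable. If the cost is less than $1/\lambda$, then for every active $\gamma$
the preorder $\le_\gamma$ has a single class.
\end{lemma}

\begin{proof}
For the first claim, apply the map to each coordinate of each variable.

An assignment of cost less than $1$ violates no constraint $\phi_S$. The binary
constraints connect all the variables. Indeed, each tuple is adjacent to the
constant tuples of its entries, and any two elements occur in a common tuple.
So the labels are all in $A$, all in $B$, or all equal to $*$. The last case has
cost $1$. In the first case we compose the assignment with $g_0$. Thus we may
assume that each $u$ has a label $b(u)\in B$.

Declare an auxiliary atom true at $(y_1,\dots,y_r)$ if it is true at
$(1,\dots,r)$ in $b(y_1,\dots,y_r,y_r,\dots,y_r)$. Let $u$ be a variable and
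$i_1,\dots,i_r\in[d]$. The constraint for
$\pi=(i_1,\dots,i_r,i_r,\dots,i_r)$ shows that the atom is true at
$(u(i_1),\dots,u(i_r))$ exactly when it is true at $(i_1,\dots,i_r)$ in $b(u)$.
So $b(u)$ is the pull-back of this interpretation along $u$. The unary
constraints now say that every rule holds.

If the cost is less than $1/\lambda$, the original labels were in $A$. The last
claim then follows from the description of $g_0$.
\end{proof}

A {\em code} of length $R$ in a system is a family of elements $X_S$, for
$S\subseteq[R]$, such that $\Zero(X_\emptyset)$, $\One(X_{[R]})$, and
$\Sum(X_S,X_{S'},X_{S\cup S'})$ whenever $S$ and $S'$ are disjoint. Its
{\em singletons} are the elements $X_{\{i\}}$. In a model, an active pair
$\gamma=(p,h)$ {\em dominates} the code if $h$ is one of its singletons and all
its singletons satisfy $\Light_\gamma$.

\begin{lemma}
\label{lem:decode}
In any model, every code is dominated by some pair. Let $\cD$ be a finite
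nonempty set of pairs, each dominating some code. Then there is a pair
$\gamma\in\cD$ whose preorder $\le_\gamma$ has a finite number $m+1$ of classes,
and such that:
\begin{enumerate}
\item[(i)] $\Heavy_\gamma(h')$ holds for every $(p',h')\in\cD$;
\item[(ii)] in every code, at most $2m+1$ indices $i$ satisfy
$\Heavy_\gamma(X_{\{i\}})$;
\item[(iii)] $\cT$ has an $(m+1)^D$-tiling.
\end{enumerate}
Given access to the atoms of the model, the dominating pairs, $\gamma$, $m$ and
the tiling can be found in time polynomial in $|\cD|$ and the code lengths.
\end{lemma}

\begin{proof}
In a code, consider the chain $Y_i=X_{\{1,\dots,i\}}$ for $0\le i\le R$. By
(A1), $\Low$ holds at $Y_0$ and fails at $Y_R$. So some pair
$(p,h)=(Y_{i-1},X_{\{i\}})$ is active. If a singleton $x$ fails
$\Light_{(p,h)}$, then $(p,x)$ is active by (A2), and $(p,h)\prec(p,x)$. We then
replace $h$ by $x$. By (A3) no singleton is visited twice, so this process ends
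at a dominating pair.

By (A3), the set $\cD$ has a $\prec$-minimal element $\gamma$, and this element
satisfies (i). Let $Y_0,\dots,Y_R$ be the chain of a code that $\gamma$
dominates. By (A5) the chain is nondecreasing in $\le_\gamma$. Let
$Z_0=Y_0,Z_1,\dots,Z_m$ be the first members of the successive classes that it
visits. Every step of the chain adds a light singleton. By (A6), therefore,
$\Next_\gamma(Z_{i-1},Z_i)$ holds for each $i$, and no element of the system
lies strictly between $Z_{i-1}$ and $Z_i$. Since $Y_0$ is least and $Y_R$ is
greatest, every element is equivalent to some $Z_i$. So there are exactly $m+1$
classes.

For (ii), suppose that a code has $t$ heavy indices. Start at $X_\emptyset$ and
add these indices two at a time. By (A7), each addition moves to a strictly
higher class. Hence $\lfloor t/2\rfloor\le m$.

For (iii), represent an integer $i$ with $0\le i<(m+1)^D$ by the tuple
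$\bx(i)=(Z_{i_1},\dots,Z_{i_D})$, where $i=\sum_j i_j(m+1)^{D-j}$ and
$0\le i_j\le m$. Put $T(i,j)=T_\gamma(\bx(i),\bx(j))$. By (A8) this is well
defined and has the origin tile at $(0,0)$. Passing from $i$ to $i+1$ raises one
digit by one and resets the later digits from $m$ to $0$. This is the situation
of (A9), with $z=Z_0$ and $o=Y_R$. So $T$ is a tiling. The bound on the running
time follows from the construction, as $m\le R$.
\end{proof}

\subsection{Hardness of rounding}

\noindent{\bf The symmetric instance.}
Let $\cX_N$ be the system of all subsets of $[N]$. Here $\Zero$ and $\One$ hold
for $\emptyset$ and $[N]$ respectively, and $\Sum$ means disjoint union. This
system is itself a code. A tuple $u\in\cX_N^d$ defines a distribution on $A$,
namely that of the membership vector of a uniformly random element of $[N]$.

Let $J_N$ be obtained from $I(\cX_N)$ by identifying tuples that have the same
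distribution, and keeping one copy of each constraint. Equivalently, we identify
tuples that differ by a permutation of $[N]$. The instance has at most
$(N+1)^{2^d}$ variables and can be built in time $\mathrm{poly}(N)$.

\begin{lemma}
\label{lem:symmetric}
We have $\lp(J_N)\le\lambda^{-2}$. From an assignment of cost less than $1$, one
can compute in polynomial time an $(m+1)^D$-tiling with $2m+1\ge N$. For
$N\ge2$, we have $\opt(J_N)\ge1/\lambda$.
\end{lemma}

\begin{proof}
Give each variable its own distribution. For each constraint, take the joint
distribution of the membership vectors of a random element of $[N]$. It is
supported on the $A$-version of the relation. So only the price constraint has a
cost, and that cost is $\lambda^{-2}$.

An assignment of cost less than $1$ lifts to $I(\cX_N)$. By
Lemma~\ref{lem:instance} it gives a model, which is invariant under permutations
of $[N]$. Find a dominating pair. By applying transpositions, we get a
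dominating pair $(p_i,\{i\})$ for every $i\in[N]$. Apply Lemma~\ref{lem:decode}
to these $N$ pairs. All singletons are heavy by (i), so $N\le2m+1$ by (ii), and
(iii) gives the tiling. If the cost is less than $1/\lambda$, then $m=0$, which
is impossible for $N\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
The language $\Gamma(\cT_\Pi,1,\lambda)$ has gap at most $\lambda$ by
Theorem~\ref{thm:upper}. On $J_N$, a $\beta$-rounding algorithm returns an
assignment of cost at most $\beta/\lambda^2<1$. By Lemma~\ref{lem:symmetric},
this yields an $L$-tiling with $L\ge N/2$. Taking $N=2\lceil n^{c_\Pi}\rceil$
gives a witness for $n$. This proves the first claim and one direction of the
equivalence. The other direction is Theorem~\ref{thm:advice}.
\end{proof}

\section{Hardness from Label Cover}
\label{sec:lc}

The instances $J_N$ have no integral solution close to their LP value, so they
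give no lower bound for approximation. We now force the tiling in instances that
do have such solutions. This yields our two main theorems.

\begin{theorem}
\label{thm:undecidable}
Let $\lambda\ge5000$ be rational. From a deterministic Turing machine $M$ one
can compute a language $\Gamma_M$ of arity two with the following properties.
Let $\alpha=\lambda$ if $M$ runs forever, and $\alpha=\lambda^2$ if $M$ halts.
Then $\gap(\Gamma_M)=\alpha$. For every $\eps>0$, Min-CSP$(\Gamma_M)$ has a
polynomial-time $(\alpha+\eps)$-approximation, and it is NP-hard to estimate
within any factor smaller than $\alpha$.
\end{theorem}

\begin{theorem}
\label{thm:separation}
Let $\Pi$ be a unary total search problem and let $\delta>0$. For every
sufficiently large rational $\lambda$, there is a language $\Gamma$ of arity two
such that:
\begin{enumerate}
\item Min-CSP$(\Gamma)$ has a polynomial-time $\lambda$-estimation algorithm;
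\item if it has a polynomial-time $\beta$-approximation for some
$\beta<\lambda^2$, then $\Pi$ can be solved in time $2^{O(n^\delta)}$.
\end{enumerate}
\end{theorem}

\subsection{Reduction from Label Cover}

A Label Cover instance $\cG$ is a bipartite graph with a map
$\pi_e:[R]\to[R]$ on each edge $e=(v,v')$, where $v$ is the left endpoint. A
labeling $\ell$ of the vertices satisfies $e$ if $\pi_e(\ell(v))=\ell(v')$. The
{\em value} of $\cG$ is the largest fraction of edges that a labeling satisfies.
We use the PCP theorem \cite{AS98,ALMSS98} and parallel repetition
\cite{Raz98} in the following form.

\begin{fact}
\label{fact:lc}
There is a constant $c_0$ such that, for every integer $K\ge2$, a 3-CNF formula
$\Phi$ can be transformed in time $|\Phi|^{O(\log K)}$ into a Label Cover
instance with $R\le K^{c_0}$. Its value is $1$ if $\Phi$ is satisfiable, and
less than $1/K$ otherwise.
\end{fact}

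\noindent{\bf The system of a Label Cover instance.}
Let $\cX_\cG$ contain a separate code $(X^v_S)_{S\subseteq[R]}$ for each vertex
$v$. For each edge $e=(v,v')$ and each $i\in[R]$, add the relation
\begin{equation}
\label{eq:edge}
\Sum\big(X^v_{S},\,X^v_{\{i\}},\,X^{v'}_{\{\pi_e(i)\}}\big),\qquad
\text{where } S=\pi_e^{-1}(\pi_e(i))\setminus\{i\}.
\end{equation}
The instance $I(\cX_\cG)$ can be built in time $(|\cG|2^R)^{O(d)}$.

The analysis decodes each code to a short list of labels, as is usual for
promise CSPs \cite{BBKO21}. The difference here is that the lists can be long
only if the solution contains a large tiling.

\begin{lemma}
\label{lem:lc}
If $\cG$ has value $1$, then $\opt(I(\cX_\cG))\le\lambda^{-2}$. From any
assignment of cost less than $1$, one can compute in polynomial time an integer
$m$ and an $(m+1)^D$-tiling, such that $\cG$ has value at least $1/(2m+1)$. If
the cost is less than $1/\lambda$, then $m=0$.
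\end{lemma}

\begin{proof}
Given a labeling $\ell$ that satisfies all edges, map $X^v_S$ to $1$ if
$\ell(v)\in S$, and to $0$ otherwise. This map preserves all relations,
including (\ref{eq:edge}). Lemma~\ref{lem:instance} gives the first claim.

An assignment of cost less than $1$ gives a model. Choose a dominating pair for
the code of each vertex, and apply Lemma~\ref{lem:decode} to these pairs. We get
$\gamma$, $m$ and a tiling. Let
$$\Lambda(v)=\{i\in[R]:\Heavy_\gamma(X^v_{\{i\}})\}.$$
By (i) and (ii), $1\le|\Lambda(v)|\le2m+1$ for every $v$. By (\ref{eq:edge}) and
(A4), $\pi_e(\Lambda(v))\subseteq\Lambda(v')$ for every edge $e=(v,v')$. Choose
the label of each vertex independently and uniformly from its list. Each edge is
then satisfied with probability at least $1/(2m+1)$. The last claim follows from
Lemma~\ref{lem:instance}.
\end{proof}

\subsection{Undecidability}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
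Let $\cT$ be the tiling system of $M$, and let
$\Gamma_M=\Gamma(\cT,1,\lambda)$.

Suppose that $M$ halts. By Fact~\ref{fact:tiles}, there is an $L_0$ such that
$\cT$ has no $L$-tiling with $L\ge L_0$. By Lemma~\ref{lem:symmetric}, the
instance $J_{2L_0}$ has optimum at least $1$ and LP value at most
$\lambda^{-2}$. Together with Theorem~\ref{thm:upper}, this shows that the gap
is $\lambda^2$. The constant assignment $*$ is a $\lambda^2$-approximation.

For hardness, apply Fact~\ref{fact:lc} with the constant $K=2L_0$. If $\Phi$ is
satisfiable, the optimum of $I(\cX_\cG)$ is at most $\lambda^{-2}$. If it is
not, an assignment of cost less than $1$ would give $2m+1>2L_0$ in
Lemma~\ref{lem:lc}, and hence a tiling that does not exist. So the optimum is at
least $1$.

Now suppose that $M$ runs forever. The gap is at most $\lambda$ by
Theorem~\ref{thm:upper}, and $J_2$ shows that it is at least $\lambda$. Apply
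Fact~\ref{fact:lc} with $K=2$. If $\Phi$ is unsatisfiable, the last claim of
Lemma~\ref{lem:lc} shows that the optimum is at least $1/\lambda$. So estimation
within less than $\lambda$ is NP-hard.

It remains to give the algorithm in this case. By Lemma~\ref{lem:precision}, we
may assume that the marginals lie in $\Delta_N$. Every nonzero coordinate of
every $x_v$ is then at least $1/N$. So every active pair has $1/N\le w<2$ and
$m\le N$. The part of the tiling that the rounding uses can therefore be
computed in polynomial time. The outcome of the rounding is determined by the
signs of polynomially many affine functions of $(\tau,\theta,1/s,\xi)$. We try
one point from each full-dimensional cell of this arrangement in
$\mathbb{R}^4$ that lies within the range of the parameters. By
Lemma~\ref{lem:round}, the best outcome costs at most $\lambda\,\lp(I,p)$.
\end{proof}

\subsection{Estimation versus approximation}

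\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Choose an integer $D\ge c_0c_\Pi/\delta$, and let
$\Gamma=\Gamma(\cT_\Pi,D,\lambda)$. By Theorem~\ref{thm:upper},
$\lambda\cdot\lp$ is a $\lambda$-estimate of the optimum.

Assume a polynomial-time $\beta$-approximation with $\beta<\lambda^2$. To solve
$\Pi$ on input $1^n$, let $K=2\lceil n^{c_\Pi/D}\rceil$. We describe a procedure
that, given a 3-CNF formula $\Phi$ of size $\mathrm{poly}(n)$, either decides
whether $\Phi$ is satisfiable or outputs a witness for $n$.

Build $\cG$ from $\Phi$ by Fact~\ref{fact:lc}, and run the approximation
algorithm on $I(\cX_\cG)$. If the result costs at least $1$, then $\Phi$ is
unsatisfiable, since otherwise it would cost at most $\beta/\lambda^2<1$. If it
costs less than $1$, apply Lemma~\ref{lem:lc}. There are two cases.
\begin{itemize}
\item If $2m+1\le K$, then $\cG$ has value at least $1/K$, so $\Phi$ is
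satisfiable.
\item If $2m+1>K$, then $(m+1)^D\ge n^{c_\Pi}$, so the tiling reveals a witness
for $n$.
\end{itemize}
We have $R\le K^{c_0}=O(n^\delta)$ and $|\cG|=n^{O(\log n)}$. Hence the
procedure takes time $2^{O(n^\delta)}$.

We now construct a witness bit by bit. At each step, we apply the procedure to a
formula stating that some witness for $n$ begins with a given prefix. Either
some call outputs a witness, or all the calls are answered correctly and the
search finds one. There are polynomially many calls.
\end{proof}

The proofs of Theorems~\ref{thm:rounding} and~\ref{thm:separation} also apply to
randomized algorithms, and then give randomized algorithms for $\Pi$. Indeed, an
expected cost of at most $\beta/\lambda^2$ gives a cost below $1$ with constant
probability, and the cost of an assignment can be checked.

\subsection{Promise CSPs}

A promise CSP is given by two finite relational structures $A$ and $B$ with a
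homomorphism $A\to B$. The decision problem is to distinguish instances that
have a solution in $A$ from instances that have none in $B$. The search problem
is to find a solution in $B$, given an instance that has one in $A$.

\begin{corollary}
\label{cor:pcsp}
\leavevmode
\begin{enumerate}
\item From a deterministic Turing machine one can compute a promise CSP whose
decision problem is in $P$ if the machine runs forever, and is NP-hard if it
halts.
\item For every unary total search problem $\Pi$ and every $\delta>0$, there is
a promise CSP whose decision problem is in $P$, and whose search problem cannot
be solved in polynomial time unless $\Pi$ can be solved in time
$2^{O(n^\delta)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use the structures $A$ and $B$ of Section~\ref{sec:construction}, with the
homomorphism $g_0$. Suppose that $\cT$ tiles the quadrant. Accept an instance if
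and only if it has a Basic LP solution whose local distributions are supported
on the relations of $A$. This accepts every instance with a solution in $A$. By
Lemma~\ref{lem:model}, every accepted instance has a solution in $B$. So the
decision problem is in $P$.

For the lower bounds, delete the price constraint from $I(\cX_\cG)$. If $\cG$
has value $1$, the resulting instance has a solution in $A$. Any solution in $B$
is an assignment of $I(\cX_\cG)$ of cost $1/\lambda<1$. The reductions for the
halting case of Theorem~\ref{thm:undecidable} and for
Theorem~\ref{thm:separation} therefore apply. In the latter, we stop the search
algorithm at its time bound and check its output. A failure shows that $\Phi$ is
unsatisfiable.
\end{proof}

\end{document}
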